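\documentclass[a4paper,10pt]{amsart}
\usepackage[utf8]{inputenc}
\usepackage{amssymb,amsmath,amsthm}
\usepackage{tikz-cd}
\usepackage{hyperref}

\newtheorem{thm}{Theorem}[section]
\newtheorem{lem}[thm]{Lemma}
\newtheorem{cor}[thm]{Corollary}
\newtheorem*{thm*}{Theorem}
\theoremstyle{definition}
\newtheorem{defn}[thm]{Definition}
\newtheorem{rem}[thm]{Remark}

\newcommand{\1}{\mathbf{1}}
\newcommand{\Z}{\mathbb{Z}}
\newcommand{\Q}{\mathbb{Q}}
\newcommand{\A}{\mathbf{A}}
\newcommand{\Gm}{\mathbb{G}_{\mathrm m}}
\newcommand{\T}{\mathrm{T}}
\newcommand{\SH}{\mathbf{SH}}
\newcommand{\KO}{\mathrm{KO}}
\newcommand{\KGL}{\mathrm{KGL}}
\newcommand{\GW}{\mathrm{GW}}
\newcommand{\Nil}{\mathrm{Nil}}
\newcommand{\GL}{\mathrm{GL}}
\newcommand{\SL}{\mathrm{SL}}
\newcommand{\SO}{\mathrm{SO}}
\newcommand{\OO}{\mathrm{O}}
\newcommand{\Spin}{\mathrm{Spin}}
\newcommand{\Sph}{\mathrm{S}}
\newcommand{\hy}{\mathrm{H}}
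\newcommand{\fo}{\mathrm{f}}
\newcommand{\sE}{\mathcal{E}}
\newcommand{\sL}{\mathcal{L}}
\newcommand{\sO}{\mathcal{O}}
\newcommand{\Kt}{\widetilde{K}_0}
\DeclareMathOperator{\Th}{Th}
\DeclareMathOperator{\thc}{th}
\DeclareMathOperator{\Tr}{Tr}
\DeclareMathOperator{\tr}{tr}
\DeclareMathOperator{\rk}{rk}
\DeclareMathOperator{\Pic}{Pic}
\DeclareMathOperator{\Spec}{Spec}

\title{The Image of the Motivic $J$-Homomorphism}
\author{Claude}
\date{Autonomous unpublished manuscript}

\begin{document}

\begin{abstract}
We determine the image of the motivic $J$-homomorphism over an arbitrary field, away from the characteristic, in all nonnegative weights and all Milnor--Witt stems from the third on. In this range the homotopy groups of the fiber of $\psi^k-1$ on algebraic $K$-theory (Hermitian $K$-theory at the prime $2$) split off the motivic stable stems. We also compute the group $J(X)$ of every smooth variety, including its $2$-primary part, and we find the $2$-primary order of the Hopf map $\sigma$ over every field of characteristic not two.
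\end{abstract}

\maketitle

\section{Introduction}

Adams' series \cite{Adams} has two goals. One is to compute the group $J(X)$ of vector bundles over a finite complex modulo stable fiber homotopy equivalence. The other is to find the image of the $J$-homomorphism in the stable homotopy groups of spheres. Adams operations give an upper bound for both, and cannibalistic classes give a lower bound. The Adams conjecture, proved by Quillen \cite{Quillen} and Sullivan \cite{Sullivan}, is what makes the two bounds meet. Sullivan drew a stronger conclusion: at each prime, and outside the lowest degrees, the homotopy of the fiber of $\psi^k-1$ on $K$-theory is a direct summand of the stable stems; see \cite[Chapter~V]{May}.

Ananyevskiy, Elmanto, R\"ondigs and Yakerson \cite[Theorem~6.5]{AERY} proved the motivic Adams conjecture. It says that for a vector bundle $\sE$ over a regular scheme $X$ over a field of exponential characteristic $e$, and for $k\in\Z$, there is an $N$ with
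\begin{equation}\label{eq:AERY}
\Th(k^N\otimes\sE)\cong\Th(k^N\otimes\psi^k\sE)\quad\text{in }\SH(X)[\tfrac1e].
\end{equation}
They leave its consequences for the motivic stable stems open. Meanwhile several motivic spectra modelled on the topological image of $J$ have been constructed and computed \cite{BH,BIK,KQ,BOQ}. Belmont, Isaksen and Kong \cite[Section~1]{BIK} observe that the real motivic sphere does not surject onto the homotopy of their candidate, and raise the question of its relation to vector bundles. In this paper we reach both of Adams' goals in the motivic setting.

Fix a field $F$ and a prime $\ell\ne e$. If $\ell$ is odd, let $A=\KGL$ and let $k>0$ generate $(\Z/\ell^2)^\times$. If $\ell=2$, let $A=\KO$ be Hermitian $K$-theory and let $k=3$. Put $E=A_{(\ell)}$, let $\psi$ be the stable $k$-th Adams operation on $E$, and define $L$ by the fiber sequence
\[
L\longrightarrow E\xrightarrow{\ \psi-1\ }E.
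\]
Choose a lift $\1_{(\ell)}\to L$ of the unit of $E$. General linear groups act on Thom spectra, and orthogonal groups act on affine quadrics. This gives homomorphisms (Definition~\ref{def:J})
\[
J\colon\pi_{n+1+(w)}E(X)\longrightarrow\pi_{n+(w)}\1(X)_{(\ell)}.
\]

\begin{thm*}[Theorem~\ref{thm:image}]
Let $X$ be a smooth variety over $F$, for instance $\Spec F$, and let $n\ge3$, $w\ge0$.
\begin{enumerate}
\item The kernel of $J$ is the image of $\psi-1$.
\item The unit map $\pi_{n+(w)}\1(X)_{(\ell)}\to\pi_{n+(w)}L(X)$ is split surjective, by a section whose image contains the image of $J$.
\end{enumerate}
\end{thm*}

For example, if $\ell$ is odd, then $\pi_{n+(0)}\1(F)_{(\ell)}$ has a direct summand which is an extension of the $\psi^k$-invariants in $K_n(F)_{(\ell)}$ by the $\psi^k$-coinvariants of $K_{n+1}(F)_{(\ell)}$. At the prime $2$, the image of $J$ in $\pi_{4j-1+(4j)}\1(F)_{(2)}$ is an explicit quotient of the Grothendieck--Witt ring of $F$. In particular the $2$-primary order of $\sigma$ is $16$ if $-1$ is a sum of four squares in $F$, and $32$ otherwise (Corollary~\ref{cor:sigma}). This explains the order found over $\mathbb R$ by Dugger and Isaksen \cite{DI17}, a point left for future work in \cite{AERY}.

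For a connected smooth variety $X$, let $J(X)$ be the image of $\Th\colon\Kt(X)\to\Pic(\SH(X)[\frac1e])$, where $\Kt$ denotes classes of rank zero. Let $\hy\colon K_0(X)\to\GW(X)$ be the hyperbolic map, and let $\Nil(X)$ be the nilradical of $\GW(X)$.

\begin{thm*}[Theorem~\ref{thm:JX}]
The group $J(X)$ is the direct sum of its $\ell$-primary parts for $\ell\neq e$, and
\[
J(X)_{(\ell)}\cong
\begin{cases}
\Kt(X)_{(\ell)}\big/(\psi^k-1)\Kt(X)_{(\ell)},&\ell\text{ odd},\\[2pt]
\operatorname{im}\bigl(\hy\colon\Kt(X)_{(2)}\to\Nil(X)_{(2)}\big/(\psi^3-1)\Nil(X)_{(2)}\bigr),&\ell=2.
\end{cases}
\]
\end{thm*}

Thus Adams operations decide exactly when a Thom spectrum is trivial. In contrast to topology, $J(X)$ can be infinite for a smooth projective complex variety (Corollary~\ref{cor:threefold}).

\begin{rem}[Earlier work]
The stems $n=1,2$ are computed in \cite{RSO1,RSO2}, and the $\eta$-inverted sphere in \cite{BH}. The $v_1$-periodic stems over algebraically closed fields of characteristic zero are computed in \cite{CQ}, and some of Adams' periodic families are lifted to general fields in \cite{Quigley}. The spectrum studied in \cite{BIK,KQ} is formed from the completion of the very effective cover of $\KO$. Passing to this cover does not change the groups $\pi_{n+(w)}$ for $n,w\geq0$. The completion of our $L$ at $(2,\eta)$ is the $\KGL/2$-local sphere \cite{BOQ}.
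\end{rem}

\begin{rem}[Scope]
We prove nothing about negative weights or about the prime $e$. The group that splits off is the homotopy group of $L$; we do not claim that its subgroup $\operatorname{im}J$ always does. The odd-primary part of the second theorem follows from \eqref{eq:AERY} by the classical argument of Adams and Atiyah--Tall \cite{AT}. The splitting theorem and the $2$-primary results need more.
\end{rem}

The overall plan is that of Adams and Sullivan, and the proof has three steps.

\textbf{(1)} The upper bound. At odd primes this is \eqref{eq:AERY}. At the prime $2$ vector bundles do not provide enough relations. We attach to a quadratic bundle $V$ the sphere $\Sph(V)$ of its affine quadric, as in \cite{Hu,Bachmann}, and construct a map $\Sph(V)\to\Sph(\psi^3V)$ of odd degree (Lemma~\ref{lem:phi}). We need neither additivity nor invertibility of $\Sph(V)$.

\textbf{(2)} The lower bound. We construct a cannibalistic class with values in $\GW(X)_{(2)}$ and identify it with the action of $\psi$ on Thom classes (Lemma~\ref{lem:thom}).

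\textbf{(3)} The comparison of the bounds. In topology it is made on the homotopy groups of $BU$ and $BSO$, which are cyclic. Their motivic counterparts are the $K$-groups of all fields, which are unknown. We show instead that every natural operation, additive or not, acts by scalars on the graded pieces of the filtration by codimension of support (Lemma~\ref{lem:scalar}). Applied to the varieties $\SL_r$ and $\Spin_{2r}$, this controls the higher $K$-groups of all fields at once.

We use the following notation.

\medskip
\begin{tabular}{l|l}
$F$, $e$ & the base field and its exponential characteristic\\
$\ell,A,k,E,\psi,L$ & as above; $e\neq2$ whenever $\KO$ or quadratic forms occur\\
$\Lambda$ & $\Z_{(\ell)}$ for odd $\ell$, and $\GW(F)_{(2)}$ for $\ell=2$\\
$S^{n+(w)}$, $\T^p$ & the spheres $S^n\wedge\Gm^{\wedge w}$ and $S^{p+(p)}$\\
$\pi_{n+(w)}M(X)$ & $[S^{n+(w)}\wedge X_+,M]$ for a motivic spectrum $M$\\
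$M^{-i}(Y)$ & $[S^i\wedge Y,M]$ for a pointed motivic space $Y$\\
$X_Z$ & $X/(X-Z)$ for a closed subset $Z\subseteq X$\\
$\fo$, $\hy$ & the forgetful and hyperbolic maps\\
$h$, $\tau$ & the hyperbolic plane and the standard symplectic plane
\end{tabular}

\section{Preliminaries on $K$-theories}

This section collects the properties of algebraic and Hermitian $K$-theory used below. Both main theorems are unaffected if $X$ is replaced by a Jouanolou device. A smooth affine $F$-variety is a cofiltered limit of smooth affine varieties over the prime field. By continuity \cite[Proposition~C.12]{Hoyois14} we therefore assume in their proofs that $F$ is a prime field and, where convenient, that $X$ is affine.

One has $\KO^0(X_+)=\GW(X)$, and the Bott sequence \cite[Theorem~6.1]{Schlichting}
\begin{equation}\label{eq:bott}
\pi_{n+(w)}\KGL\xrightarrow{\hy}\pi_{n+(w)}\KO\xrightarrow{\eta}\pi_{n+(w+1)}\KO\xrightarrow{\fo}\pi_{n+(w+1)}\KGL
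\end{equation}
is exact. For a field $K$, the group $\pi_{m+(m)}\KO(K)$ is $\GW(K)$, $\Z/2$, $\Z$, $0$ for $m\equiv0,1,2,3\pmod 4$. As a $\GW(K)$-module it is generated by an element $g_m$ defined over $F$. This is the periodicity element if $4\mid m$, and $\hy\beta^m$ otherwise, where $\beta$ is the Bott element. For even $m$ one has $\fo\hy\beta^m=2\beta^m$. If $A=\KGL$ we put $g_m=\beta^m$.

The operation $\psi^k$ on $K_0$ extends to an endomorphism of the ring spectrum $\KGL[\frac1k]$ \cite{Riou}. Let $\GW^-(X)=\KO^{4,2}(X)$ be the Grothendieck--Witt group of symplectic bundles. Exterior powers make $\GW(X)\oplus\GW^-(X)$ a $\lambda$-ring \cite{Zibrowius,FH}, so it carries the operation $\psi^3=(\lambda^1)^3-3\lambda^1\lambda^2+3\lambda^3$. This is the identity on $\GW$ of a field. By \cite[Section~5]{FH} there is an endomorphism $\psi$ of the ring spectrum $\KO[\frac13]$, compatible with $\fo$, which equals $\psi^3$ on $\GW(X)$ and $\omega^{-1}\psi^3$ on $\GW^-(X)$. Here
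\[
\omega=3\tau^2-3=6h-3,\qquad\text{and}\qquad \psi(g_{4j})=\omega^{2j}g_{4j}.
\]

The spaces $\Omega^\infty\KGL$ and $\Omega^\infty\KO$ are filtered colimits of smooth affine schemes, namely of affine models of Grassmannians and of orthogonal Grassmannians. Their loop spaces are $\GL$ and $\OO$ \cite{MV,ST}. Hence, as in \cite{Riou}, a natural operation on $K_0$ or $\GW$ of smooth affine schemes extends uniquely to compact motivic spaces, and identities between operations persist.

\begin{defn}\label{def:BN}
Let $G\subseteq\GL_m$ be $\SL_m$ or a split special orthogonal group, and let $N\geq2m$. Put
\[
W_N=\GL_N/\GL_{N-m}=\SL_N/\SL_{N-m},\qquad B_N=W_N/G.
\]
These are smooth connected affine varieties. Every $G$-torsor over an affine variety is pulled back from $W_N\to B_N$ for some $N$. The orbit map $G\to W_N$ of the base point is $\A^1$-homotopic to the constant map, because it lifts to $g\mapsto\operatorname{diag}(g,g^{-1},1)$, which is a product of elementary matrices.
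\end{defn}

\begin{lem}\label{lem:GW}
Let $X$ be a connected smooth variety and $K=F(X)$.
\begin{enumerate}
\item The ring $\GW(X)_{(2)}$ is local, and its units are the elements of odd rank.
\item $\Nil(X)$ consists of the elements whose rank, and whose signatures at all orderings of $K$, are zero.
\item An element of $\GW(K)_{(2)}$ whose rank and signatures are all $\pm1$ is a unit of $\GW(K)$.
\end{enumerate}
\end{lem}
\begin{proof}
We use the following classical facts \cite[Chapter~V]{EKM}. The ring $\GW(K)$ is integral over $\Z$ and has a single prime ideal containing $2$. Its nilradical is its torsion subgroup, which is $2$-primary. Rank and signatures identify $\GW(K)[\frac12]$ with the product of $\Z[\frac12]$ and the ring of locally constant $\Z[\frac12]$-valued functions on the space of orderings. Moreover, the kernel of $\GW(X)\to\GW(K)$ consists of nilpotent elements by \cite[Corollary~2.7]{AERY}.

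This gives (2). An element of odd rank has an inverse in $\GW(K)_{(2)}$ which is a polynomial in that element, and (1) follows. An element as in (3) is integral after inverting $2$, so it lies in $\GW(K)$. Its square is $1$ plus a nilpotent element.
\end{proof}

In particular $\Lambda$ is always local, and its units are detected by the rank.

\section{A digression on supports}

Adams operations act by scalars on the graded pieces of the filtration by codimension of support \cite{GS}. We need this for Hermitian $K$-theory, and for operations about which nothing is known except their naturality.

\begin{defn}
Let $i\in\{0,1\}$. An \emph{operation of degree $i$} is a family of maps $\Theta\colon A^{-i}(Y)\to E^{-i}(Y)$ which preserve zero and are natural in the pointed motivic space $Y$. It need only be defined on the spaces to which we apply it. For $m\geq1+i$, regard $g_m$ as an element of $A^{-i}(S^{m-i+(m)})$ and choose $c_m(\Theta)\in\Lambda$ with $\Theta(g_m)=c_m(\Theta)g_m$.

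For $p\ge1$ put $m(p)=p+i$ if $\ell$ is odd. If $\ell=2$, let $m(p)$ be $1$ if $p+i=1$, and the largest even number not exceeding $p+i$ otherwise.
\end{defn}

By naturality, an operation is additive on simplicial suspensions.

\begin{lem}\label{lem:generators}
Let $K$ be a field over $F$, let $p\geq1$ and $m=m(p)$. The abelian group $\pi_{p+i+(p)}A(K)$ is generated by the pullbacks of $g_m$ along unstable pointed maps
\[
\T^p\wedge\Spec K_+\to S^{m-i+(m)}.
\]
\end{lem}
\begin{proof}
For $a\in K^\times$ we have the unstable maps $[a]\colon\Spec K_+\to\Gm$ and $\langle a\rangle\colon\T\to\T$. We also have the Hopf maps $\eta\colon S^{1+(2)}\to S^{1+(1)}$ and $\eta_{\mathrm{top}}\colon S^3\to S^2$. For $\KGL$ the groups are generated by $\beta^p$ and by the elements $[a]\beta^{p+1}$ respectively. So let $A=\KO$.

The class $\eta_{\mathrm{top}}\in\pi_{1+(0)}\KO$ is represented by the transposition of $\langle1,1\rangle$. This has determinant $-1$, so it is not in the image of $\hy$. By \eqref{eq:bott} and periodicity, $\eta\eta_{\mathrm{top}}g_{4j}=g_{4j+1}$.

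\textbf{[$i=0$]} If $4\mid p$, the elements $\langle a\rangle g_p$ generate. If $p\equiv1\pmod4$ and $p>1$, then $\eta\eta_{\mathrm{top}}g_{p-1}$ generates. The other cases are clear.

\textbf{[$i=1$]} By \eqref{eq:bott}, the group is generated by the elements $[a]\hy\beta^{p+1}$ together with lifts along $\eta$ of the kernel of $\fo$ on $\pi_{p+1+(p+1)}\KO(K)$.

If $p\equiv3\pmod4$, this kernel is generated by the elements $(\langle a\rangle-1)g_{p+1}=\eta[a]g_{p+1}$, and $\hy\beta^{p+1}$ is a multiple of $g_{p+1}$ by an element of $\GW(F)$. If $p\equiv1$, the kernel is zero and $\hy\beta^{p+1}=g_{p+1}$. If $p\equiv2$, both contributions vanish. If $p\equiv0$, we get the generators $\eta_{\mathrm{top}}g_p$ and $[a]\eta\eta_{\mathrm{top}}g_p$. In that case $p\ge4$, so the Hopf maps exist on the spheres in question.
\end{proof}

\begin{lem}\label{lem:scalar}
Let $\Theta$ be an operation of degree $i$. Let $Z$ be a closed subset of codimension at least $p\geq1$ in a smooth variety $X$, and let $a\in A^{-i}(X_Z)$. Then
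\[
\Theta(a)-c_{m(p)}(\Theta)\,a
\]
comes from $E^{-i}(X_{Z'})$ for some closed $Z'\subseteq Z$ of codimension at least $p+1$ in $X$.
\end{lem}
\begin{proof}
Since $F$ is perfect, we can choose $Z'$ such that $U=Z-Z'$ is smooth of pure codimension $p$ with trivial normal bundle. Homotopy purity gives a cofiber sequence
\[
\T^p\wedge U_+\to X_Z\to X_{Z'}.
\]
Let $K$ be the function field of a component of $U$. On $\T^p\wedge\Spec K_+$ the operation $\Theta$ is additive. By Lemma~\ref{lem:generators} and naturality, it is multiplication by $c_{m(p)}(\Theta)$ there. So our class vanishes on $\T^p\wedge U_+$ once $Z'$ is large enough.
\end{proof}

For connected $X$, let $\mathrm F^p\subseteq E^0(X_+)$ be the ideal of classes coming from some $X_Z$ with $Z$ of codimension at least $p$. It vanishes for $p>\dim X$. An element of $\mathrm F^1$ vanishes on every local ring of $X$; for $\GW$ this is \cite{Ojanguren}. Hence $\mathrm F^1\cdot\mathrm F^p\subseteq\mathrm F^{p+1}$, and
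\[
(1+\mathrm F^p)/(1+\mathrm F^{p+1})\cong\mathrm F^p/\mathrm F^{p+1}\qquad(p\geq1).
\]

\section{Spheres of quadratic bundles}

The aim of this section is Lemma~\ref{lem:phi}, which supplies the relations that \eqref{eq:AERY} misses at the prime $2$.

\begin{defn}
A \emph{quadratic bundle} over an $F$-scheme $Z$ is a vector bundle $V$ with a nondegenerate symmetric bilinear form. We write $q(v)$ for the value of the form on $(v,v)$. The quadric $Q(V)=\{q=1\}$ is smooth over $Z$, and we set
\[
\Sph(V)=\operatorname{cofib}\bigl(\Sigma^\infty_\T Q(V)_+\to\1_Z\bigr)\in\SH(Z).
\]
\end{defn}

This construction commutes with base change. The scheme $Q(V)$ is the complement of a smooth hyperplane section in a smooth projective quadric bundle. By purity and Atiyah duality, $\Sph(V)$ is therefore strongly dualizable. Its dual is the fiber of $\1_Z\to\varpi_*\1$, where $\varpi\colon Q(V)\to Z$ is the projection.

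The next lemma is a relative form of an observation in \cite{Bachmann}.

\begin{lem}\label{lem:hyperbolic}
There is an isomorphism $\Sph(V\perp\hy\sE)\cong\Sph(V)\wedge\Th(\sE)$, natural with respect to base change and to isomorphisms of $V$ and $\sE$.
\end{lem}
\begin{proof}
Project $Q=\{q(v)+y(x)=1\}\subseteq V\times\sE\times\sE^\vee$ to the coordinate $x\in\sE$. Over the complement of the zero section, $Q$ is an affine bundle over $V\times(\sE-0)$, so there the projection is a motivic equivalence. The projection is transversal to the zero section, whose preimage is $Q(V)\times\sE^\vee$. By purity, the cofiber of $Q\to\sE$ is the cofiber of $Q(V)_+\wedge\Th(\sE)\to\Th(\sE)$.
\end{proof}

If $Z$ is affine, every $y\in\GW(Z)$ has the form $V-\hy\sE$, and two quadratic bundles with the same class become isometric after adding a hyperbolic bundle. So $\Sph(y):=\Sph(V)\wedge\Th(\sE)^{-1}$ is well defined up to isomorphism, and
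\begin{equation}\label{eq:module}
\Sph(y+\hy x)\cong\Sph(y)\wedge\Th(x)\qquad\text{for }x\in K_0(Z).
\end{equation}

A quadratic bundle $M$ of rank two is a twisted form of the plane with $q=xy$, whose isometry group is $\OO_2=\Gm\rtimes\Z/2$. Let $M^{(3)}$ be the bundle induced by the endomorphism of $\OO_2$ that cubes $\Gm$ and fixes $\Z/2$. The formula $(x,y)\mapsto(x^3,y^3)$ defines a morphism of schemes $M\to M^{(3)}$, written $v\mapsto v^3$, with $q(v^3)=q(v)^3$. For a finite \'etale morphism $\pi\colon Z'\to Z$ and a quadratic bundle $M$ over $Z'$, let $\Tr M$ be $\pi_*M$ with the form $\tr\circ q$.

\begin{lem}\label{lem:trace}
Let $\pi\colon Z'\to Z$ be a composite of \'etale double covers of smooth affine varieties, and let $M$ be a quadratic bundle of rank two over $Z'$. Then $\psi^3(\Tr M)=\Tr M^{(3)}$ in $\GW(Z)$.
\end{lem}
\begin{proof}
Decomposing representations of $\OO_2$ into weight spaces gives isometries
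\[
M^{\otimes3}\cong M^{(3)}\perp M\perp M\perp M,\qquad M\otimes\lambda^2M\cong M.
\]
In both cases the forms obtained differ from the standard ones by the square $\frac14$. Hence $\psi^3M=M^{(3)}$.

It remains to show that $\psi^3$ commutes with $\Tr$ for a double cover. Let $P$ be a quadratic bundle on the cover, let $P'$ be its conjugate, and put $V=\Tr P$. Then $\pi^*V=P\perp P'$. By descent, $\lambda^3V=\Tr(\lambda^3P+P'\lambda^2P)$. The projection formula now gives
\begin{align*}
\psi^3V&=\Tr\bigl(P\cdot\pi^*(V^2-3\lambda^2V)\bigr)+3\lambda^3V\\
&=\Tr\bigl(\psi^3P+(PP'^2-P'P^2)+3(P'\lambda^2P-P\lambda^2P')\bigr).
\end{align*}
Each inner bracket is the difference of a class and its conjugate, so it has trace zero.
\end{proof}

Cubing does not map $Q(\Tr M)$ to $Q(\Tr M^{(3)})$. We get around this by means of a singular variety that receives maps from both.

\begin{lem}\label{lem:cube}
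Let $\pi\colon Z'\to Z$ be finite \'etale of degree $r$, and let $M$ be a quadratic bundle of rank two over $Z'$. There is a morphism $\Sph(\Tr M)\to\Sph(\Tr M^{(3)})$ in $\SH(Z)$ whose degree at every geometric point divides $3^r$.
\end{lem}
\begin{proof}
Regard $R=\pi_*\sO$, $\pi_*M$ and $C=\pi_*M^{(3)}$ as schemes over $Z$. The last two map to $R$ by $q$. Put $D=\{(t,w)\in R\times_ZC: q(w)=t^3\}$ and consider the morphisms over $R$
\[
\pi_*M\xrightarrow{\ a\ }D\xleftarrow{\ b\ }C,\qquad a(v)=(q(v),v^3),\quad b(w)=(q(w),q(w)w).
\]
Over the hyperplane $\Delta=\{\tr t=1\}\subseteq R$ they restrict to
\[
Q(\Tr M)\xrightarrow{\ a\ }D_\Delta\xleftarrow{\ b_\Delta\ }Q(\Tr M^{(3)}).
\]

Call a morphism of $T$-schemes a \emph{$T$-equivalence} if it induces an isomorphism between the direct images of $\1$ in $\SH(T)$. This property is preserved by smooth base change and by composing the structure maps with a morphism $T\to T'$. It can be checked on a Nisnevich cover of $T$. We claim that $b$ is an $R$-equivalence and that $b_\Delta$ is a $\Delta$-equivalence. We argue by induction on $r$, the case $r=0$ being trivial.

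Let $\widetilde Z\to Z$ be the finite \'etale scheme that classifies decompositions $Z'=Z_0\sqcup Z_1$ with $Z_1$ of positive degree. Over $\widetilde Z$ we have $R=R_0\times R_1$, $C=C_0\times C_1$ and $b=b_0\times b_1$. Let $U\subseteq R_0\times R_1$ be the open subset where $t$ is invertible on $Z_1$. Then $U\to R-0$ is a Nisnevich cover: it is \'etale, and a field-valued point $t$ lifts by taking for $Z_0$ its zero locus.

Where $t$ is invertible on $Z_1$, the map $b_1$ is an isomorphism and $C_1\to R_1$ is smooth. So the pullback of $b$ to $U$ is the base change of $b_0$ along the smooth morphism $U\times_{R_1}C_1\to R_0$. By induction it is a $U$-equivalence. The same argument applies to the preimage $U_\Delta$ of $\Delta$ in $U$. Indeed $U_\Delta\to R_0$ is smooth, because the trace is a surjective linear form on $R_1$. This proves the claim for $b_\Delta$.

It also shows that the cone of $b^*$ in $\SH(R)$ is supported on the zero section. Such an object vanishes if its direct image in $\SH(Z)$ does. That is the case here, because $C$ and $D$ are contracted to $Z$ by the homotopies $w\mapsto sw$ and $(t,w)\mapsto(s^2t,s^3w)$. The claim is proved.

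Pushing forward to $Z$, we obtain $a^*(b_\Delta^*)^{-1}\colon\Sph(\Tr M^{(3)})^\vee\to\Sph(\Tr M)^\vee$. We take its dual. The construction commutes with base change. Indeed, the exchange maps commute with $a^*$ and $b_\Delta^*$, and they are isomorphisms for the two quadrics by dualizability.

Over an algebraically closed field,
\[
D_\Delta=\Bigl\{\textstyle\sum t_i=1,\ x_iy_i=t_i^3\Bigr\},
\]
and the coordinates $x_i$ map $D_\Delta$ to $\A^r-0$. The composite with $a$ is the standard equivalence $Q(\Tr M)\to\A^r-0$ followed by $(x_i)\mapsto(x_i^3)$. So a map of degree $3^r$ factors through our morphism.
\end{proof}

We now use a transfer, following \cite{BG} and \cite[Section~6]{AERY}. Let $r\geq2$ be a power of two, $V_0=\hy(F^r)$ and $G=\SO(V_0)$. Let $V$ be the tautological quadratic bundle over $B_N$. Put
\[
P=(V\otimes\lambda^2V)^{\perp3},\qquad V'=V^{\otimes3}\perp(\lambda^3V)^{\perp3}\perp\langle-1\rangle P.
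\]
Then $\psi^3V=V'-\hy P$, and we use the model $\Sph(\psi^3V)=\Sph(V')\wedge\Th(P)^{-1}$. The bundles $V'$ and $P$ are associated with representations $V_0'$ and $P_0$ of $G$. The quadratic space $V_0'$ is hyperbolic, since $\psi^3$ is the identity on $\GW(F)$.

\begin{lem}\label{lem:phi}
There is a morphism $\varphi\colon\Sph(V)\to\Sph(\psi^3V)$ in $\SH(B_N)_{(2)}$ with the following property. At every point $\Spec K\to B_N$, with $K$ a field over which $V$ is hyperbolic, $\varphi$ is the localization of an isomorphism in $\SH(K)$.
\end{lem}
\begin{proof}
Let $\Pi$ be a Sylow $2$-subgroup of the symmetric group on $r$ letters. Put $\Gamma=G\cap(\OO_2\wr\Pi)$ and $Z=W_N/\Gamma$, with projection $f\colon Z\to B_N$. Then $f^*V=\Tr M$, where $M$ has rank two over a cover $Z'\to Z$ of degree $r$. This cover is a composite of double covers, because $\Pi$ is a transitive $2$-group. Lemmas~\ref{lem:trace} and~\ref{lem:cube} give a morphism
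\[
\alpha\colon f^*\Sph(V)\to f^*\Sph(\psi^3V)
\]
of odd degree at all geometric points.

\textbf{[Dualizability]} We show that $f_\sharp\1$ is strongly dualizable in $\SH(B_N)_{(2)}$. This is a Nisnevich-local property. It holds at the generic point by \cite[Theorem~3.2.1]{EK}, hence over a dense open subset $U$. Let $x\in B_N$ have residue field $K$.

If $K$ is infinite, some element of $\GL_N(K)$ moves $x$ into $U$. Lift this element to a neighborhood of $x$. Since $f$ is $\GL_N$-equivariant, over a small enough neighborhood $f$ is then a pullback of $f|_U$. If $K$ is finite, the $G$-torsor $W_N$ is trivial over $x$ by Lang's theorem, hence over a Nisnevich neighborhood of $x$. There $f$ is a product with $G/\Gamma$, and \cite{EK} applies again.

\textbf{[The degree]} We therefore have a transfer $\1\to f_\sharp\1$, compatible with base change \cite[Section~1]{Levine}. Let $\varphi$ be the composite
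\[
\Sph(V)\to f_\sharp\1\wedge\Sph(V)\cong f_\sharp f^*\Sph(V)\to\Sph(\psi^3V),
\]
where the last map is adjoint to $\alpha$. Over a geometric point of $B_N$, the map $\alpha$ is a cohomotopy class on the connected variety $G/\Gamma$, of constant odd degree. The $2$-adic realization shows that the degree of $\varphi$ is this degree times the Euler characteristic of $G/\Gamma$. For the maximal torus $T\subseteq\Gamma$, the cohomology $H^*(G/T,\Q_2)$ is the regular representation of the Weyl group, concentrated in even degrees. So the Euler characteristic is the index of $\Gamma/T$ in the Weyl group. This index is $r!/|\Pi|$, which is odd.

\textbf{[Normalization]} Pull $\varphi$ back along $\SL_N\to B_N$, where all our bundles are trivial. We get an element of $\1^0((\SL_N)_+)_{(2)}$. For any field $K$, the group $\SL_N(K)$ is generated by elementary matrices. So the value of this element at every $K$-point equals its value $c\in\GW(F)_{(2)}$ at the identity. The rank of $c$ is odd, so we may replace $\varphi$ by $c^{-1}\varphi$. Finally, a $K$-point of $B_N$ over which $V$ is hyperbolic lifts to $W_N$, and then to $\SL_N$.
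\end{proof}

\section{Cannibalistic classes}

In this section we measure the failure of Thom classes to be fixed by $\psi$. For algebraic $K$-theory this is classical. There is a homomorphism $\rho\colon\Kt(X)\to1+\Kt(X)_{(\ell)}$, commuting with $\psi^k$, such that
\[
\psi^k\thc(x)=\rho(x)\thc(x),\qquad\rho(\sL-1)=\tfrac1k(1+\sL^{-1}+\dots+\sL^{1-k}).
\]
With $B_m$ the Bernoulli numbers, the series $\log\frac{1-\exp(-t)}{t}=\sum_{m\geq1}\frac{B_m}{m}\frac{t^m}{m!}$ gives
\begin{equation}\label{eq:bernoulli}
\rho(\beta^m)=1+b_m\beta^m,\qquad b_m=(k^m-1)B_m/m;
\end{equation}
see \cite[Part~II]{Adams}. We use von Staudt's theorem in the following form. If $\ell$ is odd, then for every $m\geq1$ one of $k^m-1$ and $b_m$ is a unit of $\Z_{(\ell)}$. If $\ell=2$ and $m$ is even, then $b_m$ has $2$-adic valuation one.

For the rest of this section $\ell=2$. Related Hermitian Bott classes appear in \cite{Karoubi}.

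\begin{defn}
Adjoin to $\GW(X)_{(2)}$ an element $\zeta$ with $\zeta^2-\zeta+1=0$. For connected $X$ the resulting ring is local with residue field $\mathbb F_4$. So $\lambda_\zeta(V)=\sum_i\zeta^i\lambda^iV$ is a unit for every quadratic bundle $V$, and $\lambda_\zeta$ extends to a homomorphism on $\GW(X)$. If $V$ has rank $n$, then $\lambda^{n-i}V\cong\det V\otimes\lambda^iV$. Hence for $y$ of rank zero and trivial determinant,
\[
\varrho(y):=\lambda_\zeta(y)
\]
is invariant under $\zeta\mapsto\zeta^{-1}$, and so lies in $\GW(X)_{(2)}$. For general $y$ we put $\varrho(y)=\varrho(y-\rk y-\det y+1)$, so that $\varrho-1$ is an operation of degree $0$.
\end{defn}

The class $\varrho$ commutes with $\psi^3$, which is an endomorphism of $\lambda$-rings. We have $(1+\zeta)^2=3\zeta$ and $(1+\zeta\sL)(1+\zeta\sL^{-1})=\zeta(\sL+1+\sL^{-1})$. The splitting principle then gives
\begin{equation}\label{eq:forget}
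\fo\varrho(\hy x)=\det(x)\rho(x)\qquad\text{for }x\in\Kt(X).
\end{equation}
Let $\Nil_0(X)\subseteq\Nil(X)$ be the ideal of elements of trivial determinant.

\begin{lem}\label{lem:bijective}
For connected $X$, the class $\varrho$ induces an isomorphism
\[
\Nil_0(X)_{(2)}\xrightarrow{\ \cong\ }1+\Nil_0(X)_{(2)}.
\]
\end{lem}
\begin{proof}
Let $K=F(X)$ and let $I\subseteq\GW(K)_{(2)}$ be the augmentation ideal. Then $\Nil_0(X)_{(2)}$ is the preimage of the torsion subgroup of $I^2$. Since $K$ is finitely generated over a prime field, $I^n$ is torsion-free for large $n$ \cite[Section~35]{EKM}. So the preimages of the $I^n$, followed by the ideals $\mathrm F^p$, form a finite filtration of $\Nil_0(X)_{(2)}$. The target of $\varrho$ is a $\Z_{(2)}$-module with a corresponding filtration and the same graded pieces. We show that $\varrho$ respects the filtrations and is bijective on the graded pieces.

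\textbf{[The generic point]} Let $y=\prod_{i=1}^n(\langle a_i\rangle-1)$ with $n\geq2$. We may compute $\varrho(y)$ in the group ring of $(\Z/2)^n$. There all characters but one kill $y$, and the remaining one sends it to $(-2)^n$. Since $\bigl(\frac{1+\zeta}{1-\zeta}\bigr)^2=-3$, that character sends $\varrho(y)$ to $(-3)^{(-2)^{n-2}}$, while the others send it to $1$. Hence
\[
\varrho(y)=1+cy,\qquad c=\bigl((-3)^{(-2)^{n-2}}-1\bigr)/(-2)^n\in\Z_{(2)}^\times.
\]
Such elements $y$ generate $I^n$, and $2I^n\subseteq I^{n+1}$. Therefore $\varrho(y)\equiv1+y\pmod{I^{n+1}}$ for all $y\in I^n$. If $y\in I^2$ is torsion, the signatures of $\varrho(y)$ are roots of unity congruent to $1$ modulo $4$. So $\varrho(y)-1$ is again torsion.

\textbf{[Positive codimension]} By Lemma~\ref{lem:scalar} it suffices to show that $c_m=c_m(\varrho-1)$ is a unit for $m=1$ and for $m$ even. Let $y=\hy(\sL-1)$. Then $\langle-1\rangle y=y$, so
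\[
\varrho(y)=\frac{1+\zeta\,\hy\sL+\zeta^2\langle-1\rangle}{1+\zeta h+\zeta^2\langle-1\rangle}=1+\frac{\zeta y}{(1+\zeta)^2}=1+\frac y3.
\]
This settles $m=1$. For even $m$ we have $\varrho(\hy\beta^m)=1+c_m\hy\beta^m$. Applying $\fo$ and using \eqref{eq:bernoulli} and \eqref{eq:forget}, we get $2\rk c_m=b_m$. So $c_m$ has odd rank.
\end{proof}

The spectrum $\KO$ has multiplicative Thom classes for bundles with trivialized determinant, and these lift the Thom classes in $K$-theory \cite{PW}.

\begin{lem}\label{lem:thom}
Let $\sE$ be a vector bundle of rank $r$ with trivialized determinant over a smooth variety. Its $\KO$-Thom class satisfies $\psi\thc(\sE)=\varrho(\hy\sE-rh)\thc(\sE)$.
\end{lem}
\begin{proof}
Write $\psi\thc(\sE)=\kappa(\sE)\thc(\sE)$. Both $\kappa(\sE)$ and $\varrho(\hy\sE-rh)$ are natural, multiplicative in $\sE$, and equal to $1$ for trivial bundles. Let $\delta(\sE)$ be their difference.

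\textbf{[Rank two]} It suffices to treat the tautological symplectic bundle $U$ over the quaternionic projective spaces $\mathrm{HP}^n$. Up to a unit of $\GW(F)$, its Euler class is $b=U-\tau$. The $\KO$-cohomology of $\mathrm{HP}^n$ is a truncated polynomial ring on $b$, with $b^{n+1}=0$ \cite{PW}. From $\psi^3U=U^3-3U$ we get
\[
\kappa(U)b=\psi(b)=\omega^{-1}(U^2+U\tau+\tau^2-3)\,b.
\]
After restricting to $\mathrm{HP}^{n-1}$ we may cancel $b$.

On the other hand $\hy U=U\tau$. By \cite[Section~2]{FH}, the classes $\lambda^i(U\tau)$ for $i=1,2,3,4$ are $U\tau$, $U^2+\tau^2-2$, $U\tau$ and $1$. Hence $\lambda_\zeta(U\tau)=\zeta^2(U^2+U\tau+\tau^2-3)$, and $\lambda_\zeta(\tau^2)=\zeta^2\omega$. So $\delta(U)=0$.

\textbf{[General rank]} We use the special linear splitting principle \cite[Sections~8--9]{Ananyevskiy}. It provides a pullback, injective on Witt groups, after which $\sE$ is a sum of special linear bundles of rank at most two. So $\delta(\sE)$ vanishes in the Witt ring, that is, $\delta(\sE)=\hy z$ for some $z$. By \eqref{eq:forget} we also have $0=\fo\delta(\sE)=z+z^\vee$.

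We may assume that $\sE$ is the tautological bundle over $B_N=W_N/\SL_r$. Let $\mathfrak a$ be the augmentation ideal of the representation ring $R=\Z_{(2)}[\lambda^1,\dots,\lambda^{r-1}]$ of $\SL_r$. The rings $K_0(B_N)_{(2)}$ are quotients of $R$ by ideals cofinal with the powers of $\mathfrak a$ \cite[Section~3]{Totaro99}. So for suitable $n$ and $N'$ the restriction map factors as
\[
K_0(B_{N'})_{(2)}\to R/\mathfrak a^n\to K_0(B_N)_{(2)}.
\]
Choose $z$ over $B_{N'}$. The monomials of degree less than $n$ in the elements $\lambda^i-\binom ri$ form a basis of $R/\mathfrak a^n$, and duality permutes this basis. Since $z+z^\vee=0$, the image of $z$ in $R/\mathfrak a^n$ has the form $z_1-z_1^\vee$. Hence $\hy z=0$ over $B_N$.
\end{proof}

\section{The groups $J(X)$}

We can now compare the two bounds for $J(X)$. Besides \eqref{eq:AERY} we use the mod $m$ Dold theorem \cite[Theorem~4.7]{AERY}. It says the following for $x\in\Kt(X)$. Suppose that a morphism $\1_X\to\Th(x)$ has degree $m\in\Z$ at the generic point, with respect to some trivialization of $\Th(x)$ there. Then $\Th(m^Nx)\cong\1_X$ for some $N$.

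\begin{thm}\label{thm:JX}
Let $X$ be a connected smooth variety over a field of exponential characteristic $e$. Then $J(X)$ is a torsion group in which all orders are prime to $e$. For a prime $\ell\neq e$, a class $x\in\Kt(X)$ maps to zero in $J(X)_{(\ell)}$ if and only if
\[
x\in(\psi^k-1)\Kt(X)_{(\ell)}\quad(\ell\text{ odd}),\qquad\hy x\in(\psi^3-1)\Nil(X)_{(2)}\quad(\ell=2).
\]
\end{thm}
\begin{proof}
For every $m\geq1$, the operator $\prod_{p=1}^{\dim X}(\psi^m-m^p)$ vanishes on $\Kt(X)$ \cite{GS}. Taking $m=2$ and using \eqref{eq:AERY}, we see that $J(X)$ is torsion. If $e>1$, then $\Th(\psi^ex)\cong\Th(x)$ in $\SH(X)[\frac1e]$ by \cite[Theorem~6.7]{AERY}. So $J(X)$ is killed by $\prod_p(1-e^p)$.

Both conditions in the theorem are unchanged if $x$ is multiplied by an integer prime to $\ell$. So in proving necessity we may assume that $\Th(x)\cong\1_X$ in $\SH(X)[\frac1e]$. This isomorphism carries the $K$-theory Thom class to a unit of $K_0(X)[\frac1e]$. Dividing by its rank, we get
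\begin{equation}\label{eq:unit}
\rho(x)=\psi^k(v)/v\qquad\text{for some }v\in1+\Kt(X)_{(\ell)}.
\end{equation}

\textbf{[$\ell$ is odd]} Sufficiency is \eqref{eq:AERY}. For necessity put $M=\Kt(X)_{(\ell)}$ and consider the complex
\[
0\to M\to M\times(1+M)\to1+M\to0
\]
with maps $y\mapsto(\psi^ky-y,\rho(y))$ and $(x,v)\mapsto\rho(x)v/\psi^k(v)$. Filter it by the ideals $\mathrm F^p$. By Lemma~\ref{lem:scalar} and \eqref{eq:bernoulli}, the $p$-th graded piece is the Koszul complex of $\mathrm F^p/\mathrm F^{p+1}$ on the scalars $k^p-1$ and $b_p$. One of these is a unit, so the complex is exact. By \eqref{eq:unit}, $x=\psi^ky-y$ for some $y$.

\textbf{[$\ell=2$, necessity]} Taking determinants in \eqref{eq:unit} gives $-\det x=2\det v$ in $\Pic(X)_{(2)}$. So $\det x\cong\sL^{\otimes2}$ for a line bundle $\sL$. Replace $x$ by $x-\sL+\sL^\vee$. This does not change $\hy x$, and by Lemma~\ref{lem:hyperbolic} it does not change $\Th(x)$. Now $x=\sE-r$ with $\det\sE$ trivial. The $\KO$-Thom class gives a unit $u\in\GW(X)[\frac1e]$, and Lemma~\ref{lem:thom} gives
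\[
\varrho(\hy x)=\psi^3(u)/u\quad\text{in }\GW(X)_{(2)}.
\]

Divide $u$ by its rank, and then multiply it by its determinant, which is a form of rank one. Both factors are fixed by $\psi^3$, so the equation is preserved. Now $u$ has rank one and trivial determinant. If $F(X)$ has orderings, then $e=1$, so the signatures of $u$ are $\pm1$. They are also congruent to $1$ modulo $4$. Hence $u\in1+\Nil_0(X)_{(2)}$ by Lemma~\ref{lem:GW}.

By Lemma~\ref{lem:bijective}, $u=\varrho(y)$ with $y\in\Nil_0(X)_{(2)}$. Then $\varrho(\hy x)=\varrho(\psi^3y-y)$. Since $\hy x\in\Nil_0(X)$, the same lemma gives $\hy x=\psi^3y-y$.

\textbf{[$\ell=2$, sufficiency]} After multiplying by an odd integer, we may assume that $\hy x=\psi^3y-y$ in $\GW(X)$, with $y\in\Nil(X)$. The class $\det y-1$ lies in $\Nil(X)$ and is fixed by $\psi^3$. Subtracting it from $y$, we may assume that $\det y$ is trivial. Write $y=V-rh$ with $r\geq2$ a power of two. Then $V$ is pulled back from some $B_N=W_N/\SO(V_0)$, and $\psi^3V=V+\hy x$. Lemma~\ref{lem:phi} and \eqref{eq:module} give a morphism
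\[
\varphi\colon\Sph(V)\to\Sph(V)\wedge\Th(x)\quad\text{in }\SH(X)_{(2)}.
\]
Since $\Sph(V)$ is strongly dualizable, $\varphi$ has a trace $t\colon\1_X\to\Th(x)$.

Trivialize $\Th(x)$ over $K=F(X)$, and let $u\in\GW(K)_{(2)}$ be the degree of $t$. Since $y$ is nilpotent, $V$ is hyperbolic over the algebraic closure and over every real closure of $K$. Over these fields $\Sph(V)$ is invertible and $\varphi$ is the localization of an isomorphism. The same then holds for $t$. So the rank and the signatures of $u$ are $\pm1$, and $u$ is a unit of $\GW(K)$ by Lemma~\ref{lem:GW}. Changing the trivialization, we may assume $u=1$.

For some odd $m$, the morphism $mt$ lifts to $\SH(X)$. The lift has generic degree $m$, because $\GW(K)$ has no odd torsion. The Dold theorem gives $\Th(m^Nx)\cong\1_X$.
\end{proof}

\begin{cor}\label{cor:threefold}
If $\dim X\leq3$ and $e\neq3$, then $J(X)_{(3)}\cong\mathrm{CH}^2(X)/3$. In particular, $J(X)$ is infinite for a very general principally polarized complex abelian threefold.
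\end{cor}
\begin{proof}
Take $k=2$. On $\mathrm F^p/\mathrm F^{p+1}$ for $p=1,2,3$, the operator $\psi^2-1$ acts by $1$, $3$ and $7$. Moreover $\mathrm F^2/\mathrm F^3=\mathrm{CH}^2(X)_{(3)}$. For the abelian threefolds in question, $\mathrm{CH}^2(X)/3$ is infinite by \cite{Totaro16}.
\end{proof}

\section{The image of $J$}

We turn to the stable stems. Sullivan's argument takes place on classifying spaces. We carry it out on the groups themselves, since these are smooth varieties and Lemma~\ref{lem:scalar} applies to them.

Let $G_r=\SL_r$ if $\ell$ is odd, and let $G_r$ be the split group $\Spin_{2r}$ if $\ell=2$. Point it by the identity, and let $\iota\in A^{-1}(G_r)$ be the class of the standard representation.

\begin{lem}\label{lem:stability}
Given $N$, for all sufficiently large $r$ the class $\iota$ induces a bijection $[Y,G_r]\to A^{-1}(Y)$ for the following pointed spaces $Y$. Here $X$ is essentially smooth over $F$.
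\begin{enumerate}
\item $Y=X_Z$, with $\dim X\leq N$ and $Z$ nowhere dense.
\item $Y=S^{a+(b)}\wedge X_+$, with $a+\dim X\leq N$ and either $a\geq2$ or $a,b\geq1$.
\end{enumerate}
\end{lem}
\begin{proof}
The quotients $\SL_{n+1}/\SL_n$ and $\Spin_{n+1}/\Spin_n$ are motivic spheres whose connectivity tends to infinity. The corresponding torsors are Nisnevich-locally trivial and give motivic fiber sequences \cite{ADF,AHW}. Since the spaces $Y$ have bounded cohomological dimension, we may replace $G_r$ by $G_\infty$.

Next consider the fiber sequences of Nisnevich sheaves
\[
\SL\to\GL\to\Gm,\qquad\SO\to\OO\to\mu_2,\qquad\Spin\to\SO\to B_{\text{\rm\'et}}\mu_2.
\]
Their bases are $\A^1$-invariant, so they remain fiber sequences after motivic localization \cite[Proposition~3.15]{Hoyois17}. The space of pointed maps from $Y$ to each base is contractible. In case (1) this holds because units and $H^1_{\text{\rm\'et}}(-,\mu_2)$ restrict injectively to a dense open subset, and $H^0(-,\mu_2)$ restricts bijectively. In case (2) it holds because the loop spaces of the bases are trivial or the constant sheaf $\mu_2$.
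\end{proof}

\begin{defn}\label{def:J}
An element $g\in\GL_r(X)$ acts on $\Th(\sO_X^r)$, and an element $g\in\OO_{2r}(X)$ acts on $\Sph(\hy\sO_X^r)\cong\Th(\sO_X^r)$. In both cases we get a unit $J(g)\in\1^0(X_+)$, multiplicative in $g$. By Lemma~\ref{lem:hyperbolic}, $J$ is compatible with increasing $r$, and $J(\hy g)=J(g)$. Put
\[
j=J(\mathrm{id}_{G_r})-1\in\1^0(G_r).
\]
For $Y=S^{n+(w)}\wedge X_+$ with $n\geq2$ and $r$ large, pulling back $j$ gives the \emph{$J$-homomorphism}
\[
J\colon\pi_{n+1+(w)}A(X)=[Y,G_r]\longrightarrow\pi_{n+(w)}\1(X).
\]
We use the same letter for its localization at $\ell$.
\end{defn}

For $A=\KGL$ and $w=0$ this is the homomorphism on higher $K$-groups described in \cite[Remark~2.4]{AERY}. At the prime $2$, that homomorphism is $J\circ\hy$. From now on $r$ and $r'$ denote powers of two which are at least $4$.

\begin{lem}\label{lem:d}
For every $r$ there are $r'\geq r$ and a pointed morphism $d\colon G_r\to G_{r'}$ such that $d^*\iota=(\psi-1)\iota$ in $E^{-1}(G_r)$ and $d^*j=0$ in $\1^0(G_r)_{(\ell)}$. The number $r'$ can be taken arbitrarily large.
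\end{lem}
\begin{proof}
Let $G$ be $\SL_r$ or $\SO_{2r}$, according to the parity of $\ell$. Write $\psi^k$ of the standard representation of $G$ as a difference $R_+-R_-$. For odd $\ell$, take the positive and the negative terms of the Newton polynomial. For $\ell=2$, take $R_+=V_0'$ and $R_-=\hy P_0$ from Section~4. As $G_r$ is simply connected, both representations lift to homomorphisms $G_r\to G_{r'}$ for large $r'$. Put
\[
d(g)=R_+(g)R_-(g)^{-1}g^{-1}.
\]
The contraction in Definition~\ref{def:BN} gives a map $S^1\wedge G\to B_N$. The class of a representation in $A^{-1}(G)$ is the pullback along this map of the reduced class of the associated bundle. By naturality of $\psi$ we get $d^*\iota=(\psi-1)\iota$.

\textbf{[$\ell=2$]} Pull back the morphism $\varphi$ of Lemma~\ref{lem:phi} to $W_N$. There $V$, $V'$ and $P$ are trivialized, so $\varphi$ becomes a class $\varphi_W\in\1^0((W_N)_+)_{(2)}$. Its value at the base point is a unit. Translation by $g\in G$ changes the trivializations by the corresponding representations. Since $\varphi$ is defined over $B_N$, the restriction of $\varphi_W$ to the orbit of the base point is therefore the value at the base point multiplied by
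\[
\bigl(J(R_+(g))\,J(R_-(g))^{-1}J(g)^{-1}\bigr)^{\pm1}.
\]
The orbit map is $\A^1$-homotopic to the constant map, so this factor is $1$. Thus $J(d)=1$.

\textbf{[$\ell$ is odd]} Apply the same argument to the isomorphism \eqref{eq:AERY} over $B_N$. It shows that $J(d)^{k^a}=1$ for some $a$. The generic point of $\SL_r$ is a product of elementary matrices, so $J(d)-1$ vanishes there. Hence $J(d)-1$ is nilpotent by \cite[Corollary~2.7]{AERY}. Since $k$ is a unit of $\Z_{(\ell)}$, it follows that $J(d)=1$.
\end{proof}

\begin{lem}\label{lem:spin}
The image of $j$ in $E^0(G_r)$ is zero.
\end{lem}
\begin{proof}
For odd $\ell$ this is the invariance of the $K$-theory Thom class. For $\ell=2$ we follow Atiyah, Bott and Shapiro \cite{ABS}. Since $8\mid2r$, the half-spin representations $S^\pm$ of $G_r$ carry invariant split symmetric forms. For $v\in Q=Q(V_0)$, Clifford multiplication $c(v)\colon S^+\to S^-$ is an isometry \cite{Chevalley}. Identifying the quadratic spaces $S^+$ and $S^-$, we get a class $[c]\in\KO^{-1}(Q_+)$. Let $t$ be its boundary in
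\[
\KO^0(\Sph(V_0))\cong\KO^0(\T^r)=\GW(F)g_r.
\]
In hyperbolic coordinates, $c(x,y)$ is the sum of exterior multiplication by $x$ and contraction with $y$, from the even to the odd part of the exterior algebra. So $\fo t$ is the class of the Koszul complex, up to sign. Thus $t$ has rank $\pm1$ and generates $E^0(\T^r)$ over $\Lambda$.

We have $c(gv)=S^-(g)c(v)S^+(g)^{-1}$. So the pullbacks of $[c]$ to $G_r\times Q$ along the action and along the projection differ by a class coming from $G_r$. Such a class has boundary zero. Hence $J(\mathrm{id}_{G_r})\,t=t$, and the lemma follows.
\end{proof}

\begin{thm}\label{thm:image}
Let $X$ be a smooth variety over a field of exponential characteristic $e$. Let $\ell\neq e$ be a prime, $n\geq3$ and $w\geq0$.
\begin{enumerate}
\item The kernel of $J\colon\pi_{n+1+(w)}E(X)\to\pi_{n+(w)}\1(X)_{(\ell)}$ is the image of $\psi-1$.
\item The unit map $\pi_{n+(w)}\1(X)_{(\ell)}\to\pi_{n+(w)}L(X)$ has an additive section whose image contains the image of $J$.
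\end{enumerate}
The sections can be chosen naturally in $X$ and in the base field, as long as $\dim X$ is bounded.
\end{thm}
\begin{proof}
We make all constructions over the prime field, and regard $X$ as an essentially smooth scheme over it. Fix $N\geq n+\dim X+2$. Choose $r_0$ such that Lemma~\ref{lem:stability} holds for $G_{r_0}$ with bound $N$, and put $D=\dim G_{r_0}$. Then choose $r$ and $d\colon G_r\to G_{r'}$ as in Lemma~\ref{lem:d}, such that Lemma~\ref{lem:stability} holds for $G_r$ and $G_{r'}$ with bound $\max(N,D+1)$.

\textbf{[The diagram]} Let $C$ be the fiber of $\1_{(\ell)}\to E$, and let $\Phi$ be the fiber of $d$ in motivic spaces. We construct a diagram of fiber sequences, in which spectra stand for their infinite loop spaces:
\[
\begin{tikzcd}
\Phi\ar[r]\ar[d,"s"']&G_r\ar[r,"d"]\ar[d,"\theta"']&G_{r'}\ar[d,"\hat\jmath"]\\
\Sigma^{-1}\1_{(\ell)}\ar[r]\ar[d,"u"']&\Sigma^{-1}E\ar[r]\ar[d,equal]&C\ar[d,"\gamma"]\\
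\Sigma^{-1}L\ar[r]&\Sigma^{-1}E\ar[r,"\psi-1"]&\Sigma^{-1}E.
\end{tikzcd}
\]
The lower half is induced by the unit $u\colon\1_{(\ell)}\to L$. By Lemma~\ref{lem:spin}, $j$ lifts to a map $\hat\jmath$ into $C$. Since $d^*j=0$, the composite $\hat\jmath d$ lifts to a map $\theta$. Let $s$ be the induced map on fibers, and put $\varepsilon=\gamma\hat\jmath$. Then
\begin{equation}\label{eq:square}
\varepsilon d=(\psi-1)\theta,
\end{equation}
and the composite $\Omega G_{r'}\to\Phi\xrightarrow{s}\Sigma^{-1}\1_{(\ell)}$ is $\Omega j$ up to sign.

By Lemma~\ref{lem:stability}, $\theta$ and $\varepsilon$ define operations of degree $1$. They are defined on all the spaces that occur in Lemma~\ref{lem:scalar} for varieties of dimension at most $D$.

\textbf{[The scalars]} Let $2\leq m\leq D+1$, with $m$ even if $\ell=2$. Evaluate \eqref{eq:square} on $g_m$. The operator $\psi-1$ multiplies $g_m$ by a scalar of rank $k^m-1\neq0$. Hence $c_m(\theta)$ and $c_m(\varepsilon)$ have the same rank.

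We compute this rank modulo $k^m-1$, as Adams computes the $e$-invariant \cite[Part~IV]{Adams}. Let $y\colon S^{m-1+(m)}\to\SL_{r'}$ represent $\beta^m$. If $\ell=2$, compose it with the lift $\SL_{r'}\to\Spin_{2r'}$ of $\hy$, so that it represents $\hy\beta^m$. Let $K_y$ be the cone of $y^*j$, a spectrum with two cells $\1$ and $\T^m$. The lift $\hat\jmath y$ amounts to a class $t\in E^0(K_y)$ that restricts to $1$ on the bottom cell. By construction, $(\psi-1)t$ is the pullback of $\pm\varepsilon y\in E^0(\T^m)$ to $K_y$.

The cone of $j$ on $\SL_{r'}$ is the Thom spectrum of the rank zero bundle obtained by clutching over $S^1\wedge\SL_{r'}$. Pulling back its Thom class along $y$, we get a class $\thc\in\KGL^0(K_y)_{(\ell)}$. This group has the basis $\thc,\beta^m$, and \eqref{eq:bernoulli} gives $(\psi^k-1)\thc=\pm b_m\beta^m$. The image of $t$ in $K$-theory differs from $\thc$ by a multiple of $\beta^m$. Therefore, modulo $k^m-1$,
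\[
c_m(\varepsilon)\equiv\pm b_m\quad(\ell\text{ odd}),\qquad2\rk c_m(\varepsilon)\equiv\pm b_m\quad(\ell=2).
\]
If $\ell$ is odd, it follows that $k^m-1$ or $c_m(\varepsilon)=c_m(\theta)$ is a unit. If $\ell=2$, then $8$ divides $3^m-1$, so $c_m(\varepsilon)$ and $c_m(\theta)$ are both units.

\textbf{[Homotopy sheaves]} Let $K$ be a finitely generated field and let $2\leq i\leq N$. By Lemma~\ref{lem:stability}, $\iota$ identifies both $\pi_i(G_r)(K)_{(\ell)}$ and $\pi_i(G_{r'})(K)_{(\ell)}$ with $M=\pi_{i+1+(0)}E(K)$. The upper and lower rows of the diagram then give a commutative square of abelian groups
\begin{equation}\label{eq:M}
\begin{tikzcd}
M\ar[r,"\psi-1"]\ar[d,"\theta"']&M\ar[d,"\varepsilon"]\\
M\ar[r,"\psi-1"]&M.
\end{tikzcd}
\end{equation}
For $p\geq1$, let $M^p\subseteq M$ be the $\Lambda$-submodule generated by the pullbacks of classes in $A^{-1}((G_{r_0})_Z)$ along pointed maps $S^i\wedge\Spec K_+\to(G_{r_0})_Z$. Here $Z$ runs through the closed subsets of codimension at least $p$. Clearly $M^{D+1}=0$.

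We also have $M^1=M$. Indeed, $M$ is generated by pullbacks of $\iota\in A^{-1}(G_{r_0})$. On the big cell of $G_{r_0}$, the tautological point is a product of root elements, so $\iota$ vanishes there. Thus $\iota$ comes from $(G_{r_0})_Z$, where $Z$ is the complement of the big cell.

By Lemma~\ref{lem:scalar}, the maps $\psi-1$, $\theta$ and $\varepsilon$ preserve this filtration. They act on $M^p/M^{p+1}$ by their scalars $c_{m(p)}$. By the previous step, on each graded piece either both horizontal maps or both vertical maps of \eqref{eq:M} are bijective. So the total complex of \eqref{eq:M} is exact. In other words, $\theta$ is bijective on the kernels of $\psi-1$, and $\varepsilon$ is bijective on the cokernels.

By the five lemma, $us$ induces an isomorphism $\pi_i(\Phi)(K)_{(\ell)}\to\pi_i(\Sigma^{-1}L)(K)$ for $2\leq i<N$. A morphism of strictly $\A^1$-invariant sheaves that is bijective on fields is an isomorphism \cite{Morel}. Hence $us$ is an $\ell$-local isomorphism on the homotopy sheaves $\pi_i$ for $2\leq i<N$.

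\textbf{[Conclusion]} Let $Y=S^{n-1+(w)}\wedge X_+$. The group of maps from $Y$ to a motivic space is computed by the Postnikov spectral sequence from the homotopy sheaves $\pi_i$ with $n-1\leq i\leq n+\dim X$. Since $n-1\geq2$, the composite
\[
[Y,\Phi]_{(\ell)}\xrightarrow{\ s\ }\pi_{n+(w)}\1(X)_{(\ell)}\xrightarrow{\ u\ }\pi_{n+(w)}L(X)
\]
is an isomorphism. So $s(us)^{-1}$ is a section of $u$, with the stated naturality, and $s$ is injective. Up to sign, $J$ is the composite of $s$ with the second map in the exact sequence
\[
[Y,\Omega G_r]_{(\ell)}\xrightarrow{\ \psi-1\ }[Y,\Omega G_{r'}]_{(\ell)}\longrightarrow[Y,\Phi]_{(\ell)}.
\]
The first two groups are both $\pi_{n+1+(w)}E(X)$. This proves (1) and (2).
\end{proof}

\begin{cor}\label{cor:sigma}
Let $F$ be any field of characteristic not two, let $j\geq1$, and let $2^a$ be the largest power of two dividing $8j$. The image of $J$ in $\pi_{4j-1+(4j)}\1(F)_{(2)}$ is isomorphic to
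\[
\GW(F)_{(2)}\big/\bigl((6h-3)^{2j}-1\bigr).
\]
The element $J(g_{4j})$ has order $2^{a+1}$ if $-1$ is a sum of $2^{a-1}$ squares in $F$, and order $2^{a+2}$ otherwise. In particular, the $2$-primary order of $\sigma$ is $16$ if $-1$ is a sum of four squares, and $32$ otherwise.
\end{cor}
\begin{proof}
The first claim is Theorem~\ref{thm:image}, since $\psi(g_{4j})=\omega^{2j}g_{4j}$.

An element of $\GW(F)_{(2)}$ is a pair consisting of a rank and a class in the Witt ring $\mathrm W(F)_{(2)}$, both of the same parity. In these terms $\omega^{2j}-1=(81^j-1,\,9^j-1)$. The two entries have $2$-adic valuations $a+1$ and $a$. So an integer in the ideal $(\omega^{2j}-1)$ is divisible by $2^{a+1}$, and $2^{a+2}$ lies in this ideal.

The integer $2^{a+1}$ lies in the ideal exactly when $2^{a+1}=2^ax$ in $\mathrm W(F)_{(2)}$ for some $x$ of odd rank. Then $2-x$ is a unit, so the condition is that $2^a=0$ in $\mathrm W(F)$. This means that $-1$ is a sum of $2^{a-1}$ squares \cite[Section~31]{EKM}.

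Finally, $\sigma$ is the Hopf construction on the multiplication of the split octonions of norm one \cite{DI13}. Up to a unit, it is therefore the image under $J$ of left multiplication $Q(\hy F^4)\to\SO_8$. This map is the Clifford multiplication $c$ of Lemma~\ref{lem:spin} for $r=4$. Its class is a $2$-local unit multiple of $g_4$.
\end{proof}

\end{document}
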